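\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\bA{\mathbb A}
\newcommand\bB{\mathbb B}
\newcommand\1{\mathds 1}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\sA{\mathsf A}
\newcommand\sF{\mathsf F}
\newcommand\eps{\varepsilon}
\newcommand\trho{\tilde\rho}
\newcommand\hh{\hat h}
\newcommand\step[2]{\subsubsection*{\bf Step #1: \textit{#2}}}

\title[Mott insulators and local defects]{Mott insulators and local defects in crystals:\\ the many-body Schr\"odinger case}
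\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the electrons of a crystal with clamped nuclei using the many-body Schr\"odinger equation, with no mean-field approximation. The lattice constant is large but fixed. The interaction is the Coulomb potential for chains and wires. It has a screened tail for infinite planar and bulk crystals.

We first show that the crystal is an insulator even when its atoms have open shells: the fundamental gap is bounded below independently of the number of atoms, and the density matrix decays exponentially. In particular, dilute hydrogen is a Mott insulator, although band theory makes it a metal. The same argument gives the Mott gap of the strongly coupled Hubbard model in dimensions up to three, with any positive semi-definite long-range interaction added.

We then insert a local defect in a crystal of closed-shell atoms. The defect may be charged and may have a degenerate ground state. We prove that its energy has a thermodynamic limit and that its effect on the electrons is local.
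\end{abstract}

The mathematical theory of local defects in crystals has been built on mean-field models. Canc\`es, Deleurence and Lewin \cite{CDL} defined the energy of a defect in the reduced Hartree-Fock (rHF) model and obtained it as a thermodynamic limit; see also \cite{CL,GL}. Their theory uses the convexity of the model, and it assumes that the mean-field operator of the perfect crystal has a gap. For the Schr\"odinger equation, the general results concern the energy per unit volume \cite{F,HLS}. This quantity sees neither a single defect nor a single added electron.

There is also a physical reason to go beyond mean-field theory. The rHF operator does not depend on the spin, so it can have a gap at the Fermi level only if the number of electrons per cell is even. A lattice of hydrogen atoms is then a metal, however far apart the atoms are. Mott \cite{Mott} objected that such a lattice must be an insulator, because moving an electron from one atom to another costs Coulomb energy.

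In this article we prove Mott's assertion for the Schr\"odinger equation, and we construct the thermodynamic limit of a defect. We are not aware of an earlier proof of either statement. Both hold for the Coulomb potential when the atoms form a chain or a wire. For infinite planar and bulk crystals we have to screen the tail of the potential. The unscreened bulk case is obtained here only for the Hubbard model.

The closest earlier works deal with lattice systems. Small perturbations of a unique gapped ground state are treated in \cite{KT,Y1,DS,Has}, and Yarotsky \cite{Y1} allows relatively bounded ones. For such systems with finite-range interactions, a defect acts locally even if it closes the gap \cite{Y2,HTW}. Locality estimates in the continuum are more recent \cite{GNRS,LLS}. None of this applies to open shells, where the spins create an unperturbed ground state space of exponentially large dimension. The Mott gap is known for the one-dimensional Hubbard model from its exact solution \cite{LW}, and for some lattice bosons \cite{ALSSY}. The expansions of \cite{U} for Hubbard fermions require a positive temperature. Finally, well-separated atoms are studied in \cite{AS}, with a separation that depends on their number.

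Our method never constructs the ground state. We expand the imaginary-time evolution only along one connected cluster of charge fluctuations. Everything else, including the spins, is bounded in operator norm by the exact, unknown, ground state energy. For this to work with long-range forces, the charges of the cluster must not be able to lower the energy of the rest of the system. We obtain this by minimizing over all external charges and then proving that the minimizer vanishes.

Section~\ref{sec:model} introduces the model and our assumptions on the atoms. Section~\ref{sec:perfect} contains the results on perfect crystals and Section~\ref{sec:defect} those on defects. All proofs are in Section~\ref{sec:proofs}. The assumptions are verified for hydrogen and helium in the Appendix.

\section{The Schr\"odinger model for $N$ electrons}\label{sec:model}

We use atomic units. The electrons have spin $1/2$, or no spin as in \cite{CDL}; the proofs are the same. The lattice constant is $a$, and charges interact through
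\begin{equation}
w(r)=\frac{f(|r|/a)}{|r|}.
\end{equation}
Here $f\in C^1([0,\infty))$ is a fixed completely monotone function with $f(0)=1$ and $f(t)\le C(1+t)^{-\sigma}$ for some $\sigma\ge0$. The Coulomb potential corresponds to $f\equiv1$ and $\sigma=0$. The Yukawa potential corresponds to $f(t)=e^{-t}$, and then any $\sigma$ is allowed.

The nuclei are described by a finite family $\nu=(\nu_x)_{x\in\Z^3}$ of positive measures, with $\nu_x$ supported in $ax+[-a/8,a/8]^3$. Point nuclei are allowed. The Hamiltonian
\begin{equation}
\sum_{i=1}^N\Big(-\frac{\Delta_i}2-\sum_x w*\nu_x(r_i)\Big)+\sum_{i<j}w(r_i-r_j)+\frac12\sum_{x\ne y}\iint w(r-r')\,d\nu_x\,d\nu_y
\label{ham}
\end{equation}
acts on antisymmetric wavefunctions over the whole of $\R^3$. We denote the bottom of its spectrum by $E_\nu(N)$. For a chemical potential $\mu<0$ we set
\begin{equation}
\boxed{F_\nu=\min_{N\ge0}\big\{E_\nu(N)-\mu N\big\}.}
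\end{equation}
The minimum is attained, because the one-body operator has finitely many eigenvalues below $\mu/2$. If $N\ge1$ attains it, then $E_\nu(N)<E_\nu(N-1)$. By the HVZ theorem $E_\nu(N)$ is then an isolated eigenvalue, and its eigenfunctions decay exponentially \cite{RS,Ag}. We call these eigenfunctions the \emph{ground states} of $F_\nu$.

The crystal is made of atoms of charge $Z\in\mathbb N\setminus\{0\}$. Let $E_{\rm at}(N)$ be the energy of one such atom, with $N$ electrons and Coulomb interactions, and put
$$\mu_-=\max_{N<Z}\frac{E_{\rm at}(Z)-E_{\rm at}(N)}{Z-N},\qquad \mu_+=\inf_{N>Z}\frac{E_{\rm at}(N)-E_{\rm at}(Z)}{N-Z}\le0.$$
We always make the first of the following two assumptions. The second is used only for defects.

\medskip
\noindent\textbf{(A1)} \emph{One has $\mu_-<\mu_+$.}

\smallskip
\noindent\textbf{(A2)} \emph{The eigenvalue $E_{\rm at}(Z)$ is simple (closed shell).}
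\medskip

Assumption \textbf{(A1)} says that ionizing an atom costs more than what another atom gains from the electrons. It is a version of Property (E) in \cite{AS}.

\begin{proposition}[Hydrogen and helium]\label{prop:atoms}
For hydrogen, with or without spin, one has $\mu_-=-1/2$ and $\mu_+\ge-1/8$. Helium with spin, and hydrogen without spin, satisfy both \textnormal{\textbf{(A1)}} and \textnormal{\textbf{(A2)}}.
\end{proposition}

\section{The Schr\"odinger model for a perfect crystal}\label{sec:perfect}

A finite crystal is a finite set $\bB\subset\Z^3$, with $\nu_x=Z\delta_{ax}$ on $\bB$ and $\nu_x=0$ elsewhere. We then write $E_\bB(N)$ and $F_\bB$. The geometry enters only through
\begin{equation}
K(\bB)=\sup_{x\in\Z^3}\sum_{y\in\bB}k(x,y),\qquad k(x,y)=(1+|x-y|)^{-2-\sigma}.
\end{equation}
With $S$ a fixed finite cross-section, $K(\bB)$ is bounded independently of $\bB$ in the following cases:
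\begin{itemize}
\item chains and wires $\bB\subset\Z\times S$, with the Coulomb potential;
\item planar crystals $\bB\subset\Z^2\times S$, when $\sigma>0$;
\item all $\bB\subset\Z^3$, when $\sigma>1$.
\end{itemize}
For a planar crystal with the Coulomb potential, $K(\bB)$ grows at most like the logarithm of the diameter. We denote the unit cells by $\Gamma_x=a(x+[-1/2,1/2)^3)$.

\begin{theorem}[The Mott gap of a dilute crystal]\label{thm:mott}
Assume \textnormal{\textbf{(A1)}} and let $\mu_-<\mu_1<\mu_2<\mu_+$. There are $a_0,\kappa>0$ such that the following holds for all $a\ge a_0$ and all finite $\bB$ with $K(\bB)\le a^\kappa$. Let $N_0=Z|\bB|$. Then for every $N\ge0$,
\begin{equation}
E_\bB(N)-E_\bB(N_0)\ge\max\big\{\mu_1(N-N_0),\ \mu_2(N-N_0)\big\}.
\label{kink}
\end{equation}
In particular,
\begin{equation}
\boxed{E_\bB(N_0+1)+E_\bB(N_0-1)-2E_\bB(N_0)\ge\mu_2-\mu_1.}
\end{equation}
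Moreover, $E_\bB(N_0)$ is an eigenvalue, and the one-body density matrix $\gamma$ of any of its normalized eigenfunctions satisfies
\begin{equation}
\|\1_{\Gamma_x}\gamma\1_{\Gamma_y}\|\le Ce^{-|x-y|},
\label{decay}
\end{equation}
where $C$ may depend on $a$ but not on $\bB$.
\end{theorem}

For instance, a chain of hydrogen atoms in $\R^3$, with its usual Born-Oppenheimer Hamiltonian, has a fundamental gap of at least $3/8-o(1)$ as $a\to\infty$, uniformly in its length. The same holds for planar hydrogen crystals of diameter up to $\exp(ca^\kappa)$, and for bulk crystals of any size with the Yukawa interaction.

\begin{remark}
The theorem says nothing about the spins. They may order or not, and no spectral gap is expected in the neutral sector. This is also the obstacle in the unscreened bulk case. A pattern of spins can give the atoms small static dipoles, whose potential could become as large as the gap at long distances. We do not know how to rule this out.
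\end{remark}

On the lattice, particle-hole symmetry removes this obstacle. For a finite set $\Lambda\subset\Z^3$ and $q_x=n_{x\uparrow}+n_{x\downarrow}-1$, consider
\begin{equation}
-t\sum_{|x-y|=1}\sum_{s=\uparrow,\downarrow}c_{xs}^*c_{ys}+\frac U2\sum_xq_x^2+\frac12\sum_{x,y}W_{xy}q_xq_y,
\label{hub}
\end{equation}
and let $E_\Lambda(N)$ be its lowest eigenvalue with $N$ electrons.

\begin{theorem}[The Mott gap of the Hubbard model]\label{thm:hubbard}
There is a universal constant $c>0$ such that, for all $\Lambda$, all $|t|\le cU$ and all real positive semi-definite matrices $W$,
$$E_\Lambda(N)\ge E_\Lambda(|\Lambda|)+c\,U\,\big|N-|\Lambda|\big|.$$
\end{theorem}

This covers the usual Hubbard model ($W=0$) and the unscreened Coulomb interaction in three dimensions.

\section{Thermodynamic limit of a crystal with a defect}\label{sec:defect}

A \emph{defect of size $M$} consists of a set $\cD\subset\Z^3$ of at most $M$ sites and of arbitrary measures $(\nu_d)_{d\in\cD}$ of mass at most $M$. These replace the content of the corresponding cells. This covers vacancies, interstitials, displaced atoms, and foreign atoms or molecules. The defect need not be neutral, and we assume nothing about its spectrum. We write $F^\cD_\bB$ for the energy with the defect.

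A \emph{local observable} is a bounded operator on the Fock space over a bounded region of $\R^3$ which conserves the number of particles. We denote by $\omega_\bB$ and $\omega^\cD_\bB$ the expectations in arbitrary ground states of $F_\bB$ and $F_\bB^\cD$.

\begin{theorem}[Thermodynamic limit with a defect]\label{thm:defect}
Assume \textnormal{\textbf{(A1)}} and \textnormal{\textbf{(A2)}}, and fix $\mu\in(\mu_-,\mu_+)$ and $M$. There are $a_0,\kappa>0$ such that the following holds for all $a\ge a_0$, all $\bA\subset\Z^3$ with $K(\bA)\le a^\kappa$ and all defects of size $M$. Let $\bB$ increase to $\bA$ along any sequence of finite sets.

\smallskip
\noindent i) For every local observable $O$, $\omega_\bB(O)$ has a limit, which does not depend on the sequence.

\smallskip
\noindent ii) The defect energy
\begin{equation}
\boxed{E^\cD_\mu=\lim_{\bB\nearrow\bA}\big(F^\cD_\bB-F_\bB\big)}
\end{equation}
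exists and does not depend on the sequence. If $R$ is large and $\bB$ contains $\bA\cap\{|x|\le R\}$, then
\begin{equation}
\big|F^\cD_\bB-F_\bB-E^\cD_\mu\big|\le C\sum_{x\in\bA,\ |x|>R}|x|^{-2-\sigma}.
\label{rate}
\end{equation}

\noindent iii) If $O$ is supported in the ball of center $ax$ and radius $R_1$, then
$$\big|\omega^\cD_\bB(O)-\omega_\bB(O)\big|\le C\|O\|\,(1+|x|)^{-2-\sigma}.$$
The constants may depend on $a$, $R_1$ and the defect, but not on $\bB$.
\end{theorem}

\begin{remark}
Statement ii) is the many-body counterpart of \cite[Thm 5]{CDL}, with free boundaries in place of supercells. For a Coulomb wire the error \eqref{rate} is $O(1/R)$. The ground state need not converge near the defect, since it may be degenerate.
\end{remark}

\section{Proof of the main results}\label{sec:proofs}

We fix $\mu\in(\mu_-,\mu_+)$ and take $a$ large. The letter $C$ denotes constants that depend only on $f,\sigma,Z,\mu$ and $M$. Constants written $C_a$ may also depend on $a$.

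We enlarge $\bA$ so that it contains $\cD$; in Theorem~\ref{thm:mott} we take $\bA=\bB$. Thus $K:=K(\bA)\le2a^\kappa$. Let $u(x)=e^{-{\rm dist}(x,\bA)}$. Then
\begin{equation}
\sum_yk(x,y)u(y)\le CK,\qquad \sum_yk(x,y)u(y)k(y,z)\le CK\,k(x,z).
\label{sums}
\end{equation}
The first bound follows from $u(y)\le\sum_{z\in\bA}e^{-|y-z|}$. For the second, one of $|x-y|$ and $|y-z|$ is at least $|x-z|/2$. Two sites are called \emph{close} if $|x-y|\le7$. Sites outside $\cD$ are called \emph{regular}.

\subsection{Reduction to a lattice model}

We confine the electrons to a large box $\bigcup_{x\in\Lambda}\Gamma_x$, with $\Lambda=\{-L,\dots,L\}^3$, by Dirichlet conditions. As $L\to\infty$, the energies in the box decrease to $E_\nu(N)$ and $F_\nu$.

\step1{One species of electrons per cell}
Let $\cC_x$ be the intersection of the open box with $a(x+(-3/4,3/4)^3)$. Choose smooth real functions $\chi=(\chi_x)_{x\in\Lambda}$, each supported in the corresponding open cube, with $\sum\chi_x^2=1$ on the box and $|\nabla\chi_x|\le C/a$. We enlarge the one-body space to $\bigoplus_xL^2(\cC_x)$, and we define the kinetic energy on $\bigoplus_xH^1_0(\cC_x)$ by
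$$\mathfrak t[v]=\frac12\int|\nabla v+\mathbf Av|^2,\qquad \mathbf A=\chi\,\nabla\chi^T-\nabla\chi\,\chi^T.$$
Write $v=\chi\psi+v'$ with $\chi\cdot v'=0$. Since $\mathbf A\chi=-\nabla\chi$ and $\chi\cdot(\nabla v'+\mathbf Av')=0$, we have
$$\mathfrak t[v]=\frac12\int|\nabla\psi|^2+\mathfrak t[v'].$$
We call the component $v'$ a \emph{ghost}.

Let $\widehat H$ be the operator on the enlarged Fock space with this kinetic energy, the potentials of \eqref{ham}, and the term $-\mu N$. It conserves the number of ghosts. On the states without ghosts it is unitarily equivalent, through $\psi\mapsto\chi\psi$, to the physical Hamiltonian in the box. The same isometry turns a local observable into an operator of the same norm acting on finitely many cells.

The enlarged Fock space is a graded tensor product over $x\in\Lambda$. Let $n_x$ be the number of electrons of species $x$ and $T_x$ the second quantization of their Dirichlet Laplacian $-\Delta$. We put
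$$Z_x=\nu_x(\R^3),\qquad q_x=n_x-Z_x,\qquad \rho_x=\sum_{i\in x}\delta_{r_i}-\nu_x.$$

\step2{Splitting the interaction}
Following \cite{FL,HS}, we write
$$w(r)=\int_{|r|}^\infty\frac{w''(t)-tw'''(t)}{6t^2}\,(t-|r|)^2(2t+|r|)\,dt.$$
The fraction is positive because $w$ is completely monotone. The factor $(t-|r|)_+^2(2t+|r|)$ is a multiple of $\1_{B_{t/2}}*\1_{B_{t/2}}$, hence positive definite. Cutting the integral at $t=4a$ gives $w=w_s+w_\ell$. Both parts are nonnegative, $w_s$ is supported in $\{|r|\le4a\}$, and $w_\ell$ is positive definite. By scaling, $w_s\ge1/(Ca)$ for $|r|\le3a$, and
\begin{equation}
w_\ell+\big|w_s-|r|^{-1}\big|\le\frac Ca,\qquad |\nabla w_\ell(r)|\le\frac C{a^2}\Big(1+\frac{|r|}a\Big)^{-2-\sigma}.
\label{wl}
\end{equation}
We set $D(\rho,\rho')=\iint w_\ell(r-r')\,d\rho\,d\rho'$.

\step3{A single cell}
Let $\mathfrak k_x$ be the Fock space Hamiltonian of the electrons of species $x$, with kinetic energy $T_x/2$, nucleus $\nu_x$, interaction $w_s$ and chemical potential $\mu$. Put
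$$h_x=\mathfrak k_x-\inf\sigma(\mathfrak k_x),\qquad \hh_x=h_x+u(x).$$
For regular $x$, let $\Omega_x$ be a ground state of $h_x$ with a definite number of particles. It is the vacuum if $\nu_x=0$. For $x\in\cD$, let $\Omega_x$ be the vacuum. We write $\Pi_x=|\Omega_x\rangle\langle\Omega_x|$ and $W_{xy}=\sum_{i\in x,\,j\in y}w_s(r_i-r_j)$ for $x\neq y$.

\begin{lemma}\label{lem:cell}
For all $x$,
\begin{equation}
T_x+n_x+Z_x+n_x^2/a\le C\hh_x,\qquad \langle\Omega_x,h_x\Omega_x\rangle\le C\1_\cD(x).
\label{cell}
\end{equation}
There is $g>0$, independent of $a$, such that $h_x\ge g\1(q_x\ne0)$ for regular $x$, and $h_x\ge g(1-\Pi_x)$ under \textnormal{\textbf{(A2)}}. Finally, $\|W_{xy}\Pi_x\Psi\|\le Ca^{-1}\|n_y\Psi\|$.
\end{lemma}

\begin{proof}
The operator $-\Delta/4-\max(Z,M)/|r-r'|+|\mu|/2$ has finitely many negative eigenvalues. By the Pauli principle and an average over $r'$ with respect to $\nu_x$,
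$$\mathfrak k_x\ge\frac{T_x}4+\frac{|\mu|}2n_x+\frac{n_x(n_x-1)}{Ca}-C.$$
The last constant is absent if $\nu_x=0$. Together with $\inf\sigma(\mathfrak k_x)\le0$, this gives \eqref{cell}. It also gives the gap for empty cells and for large $n_x$.

For an atom with bounded $n_x$, \eqref{wl} shows that the min-max levels of $\mathfrak k_x$ converge, as $a\to\infty$, to those of the free atom minus $\mu n_x$. The gap then follows from \textbf{(A1)} and \textbf{(A2)}.

The last estimate is trivial if $\Omega_x$ is the vacuum. Otherwise, let $\theta(r_1)$ vanish for $|r_1-ax|\le a/16$, equal $1$ for $|r_1-ax|\ge a/8$, and satisfy $|\nabla\theta|\le C/a$. The eigenvalue equation gives $\langle\theta\Omega_x,h_x\theta\Omega_x\rangle=\frac12\|(\nabla\theta)\Omega_x\|^2\le C/a^2$. On the support of $\theta$ we have $h_x\ge-\Delta_1/2+|\mu|-C/a$, because the other $Z-1$ electrons have energy at least $\inf\sigma(\mathfrak k_x)$. Hence $\|\nabla_1(\theta\Omega_x)\|\le C/a$. A point $r'\in\cC_y$ is at distance at least $a/4$ from $ax$. Hardy's inequality therefore gives
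$$\|w_s(r_1-r')\Omega_x\|\le8/a+2\|\nabla_1(\theta\Omega_x)\|\le C/a.\qedhere$$
\end{proof}

\step4{Collecting the terms}
Define
$$R_{xy}=(1-\Pi_x)(1-\Pi_y)W_{xy}(1-\Pi_x)(1-\Pi_y)\ge0.$$
Let $\trho_x=\1(q_x\ne0)\rho_x$ for regular $x$, let $\trho_x=\rho_x$ on $\cD$, and let $\trho=\sum\trho_x$. The total charge of $\trho_x$ is $q_x$. We have $\widehat H=H+c_\nu$, where
\begin{equation}
\boxed{H=\sum_xh_x+\sum_{\{x,y\}}\big(V_{xy}+R_{xy}\big)+\frac12D(\trho,\trho)}
\label{H}
\end{equation}
and
$$c_\nu=\sum_x\Big(\inf\sigma(\mathfrak k_x)-\frac12D(\nu_x,\nu_x)\Big)+\frac12\sum_{x\ne y}\iint w_s\,d\nu_x\,d\nu_y.$$
In \eqref{H} the case $x=y$ is allowed, with $R_{xx}=0$. The form $V_{xy}$ collects the following terms:
\begin{itemize}
\item the part of $\mathfrak t$ that involves $\mathbf A$;
\item the attraction $w_s$ between the electrons of one cell and the nucleus of the other, which are at least $a/8$ apart;
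\item $W_{xy}-R_{xy}$, and $-w_\ell(0)n_x/2$ if $x=y$;
\item $D(\rho_x,\rho_y)-D(\trho_x,\trho_y)$, with a factor $1/2$ if $x=y$.
\end{itemize}
The first three vanish unless $x$ and $y$ are close. By Lemma~\ref{lem:cell} they are bounded by $Ca^{-1}(\hh_x+\hh_y)$. The last vanishes unless one of the sites, say $x$, carries a regular atom with $q_x=0$. Then $\rho_x$ is neutral, and \eqref{wl} bounds the term by $Ca^{-1}k(x,y)(n_y+Z_y)$. Altogether
\begin{equation}
\pm V_{xy}\le\Theta_{xy}:=\frac Ca\big(b(x,y)\hh_y+b(y,x)\hh_x\big),
\label{V}
\end{equation}
where $b(x,y)=k(x,y)\1_\bA(x)+\1(|x-y|\le7)$.

The form $V_{xy}$ depends only on the content of the two cells and conserves $n_x+n_y$. If $x$ and $y$ are not close, it conserves $n_x$ and $n_y$ separately, and it vanishes when $\nu_y=0$ and $n_y=0$.

\subsection{A local stability estimate}

From now on
$$\eps=a^{-1/2},\qquad\tau=\log a,\qquad\beta=\min(1/8,\,g/4),\qquad\delta=a^{-\beta},\qquad\kappa=\beta/2.$$
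We allow each $V_{xy}$ in \eqref{H} to be multiplied by a number in $[0,1]$. For a signed measure $\xi$ on the closed box, with total variation $|\xi|$, let $H(\xi)$ be obtained by replacing $\trho$ with $\trho+\xi$. Let $E(\xi)$ be its lowest eigenvalue on the whole Fock space. We say that $H(\xi)$ is \emph{stable} if
\begin{equation}
E(\xi+\xi')\ge E(\xi)-\eps|\xi'|\qquad\text{for all }\xi'.
\label{stable}
\end{equation}

Let $Y\subset\Lambda$. Consider a partition of $\Lambda$ in which $\Lambda\setminus Y$ lies in a single block, the main block. Delete from $\frac12D(\trho+\xi,\trho+\xi)$ all interactions between different blocks, counting $\xi$ in the main block. A convex combination of such expressions will be called a \emph{$Y$-partitioned} long-range term.

\begin{lemma}\label{lem:local}
Assume that $H(\xi)$ is stable. Let $H^Y$ be obtained from it by deleting the $V_{xy}$ that meet $Y$ and by using a $Y$-partitioned long-range term. Then
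\begin{equation}
H^Y-12a^{1/4}\!\!\sum_{\{x,y\}\cap Y\ne\emptyset}\!\!\Theta_{xy}\ \ge\ E(\xi)+\frac12\sum_{x\in Y}h_x-C\sqrt\eps\,|Y|-C|Y\cap\cD|.
\label{local}
\end{equation}
In particular, $\langle h_x\rangle\le C$ in every ground state of $H(\xi)$.
\end{lemma}

\begin{proof}
It suffices to consider one partition. Call $\mathcal H$ the left side of \eqref{local}, and let $Y'\supset Y$. Drop the $R_{xy}$ that meet $Y'$ and the energies of all blocks but the main one; these terms are nonnegative. This gives
$$\mathcal H\ge\sum_{x\in Y'}h_x+H_{\rm out}-12a^{1/4}\sum_{\{x,y\}\cap Y'\ne\emptyset}\Theta_{xy}.$$
Here $H_{\rm out}$ is the Hamiltonian of the sites outside $Y'$, in the external charge $\xi+\xi_1$, and $\xi_1$ is the sum of the $\trho_x$ over the sites of $Y'$ in the main block.

We may regard $\xi_1$ as a fixed measure, by fixing the positions of the electrons of $Y'$. Put $\xi'=\xi_1+\sum_{d\in Y'\cap\cD}\nu_d$, and test $H(\xi+\xi')$ on states equal to $\Omega_x$ at every $x\in Y'$. On such states the $R_{xy}$ meeting $Y'$ vanish, and the long-range term is that of $H_{\rm out}$. By \eqref{cell}, \eqref{V} and \eqref{stable},
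$$H_{\rm out}\ge E(\xi)-C\eps\sum_{x\in Y'}\hh_x-C|Y'\cap\cD|-C\sum_{\{x,y\}\cap Y'\ne\emptyset}\Theta_{xy}.$$

Define $(\cK\eta)(y)=(C'K)^{-1}\sum_x\eta(x)b(x,y)$. By \eqref{sums} we can choose $C'$ so that $\cK1\le1$, and so that $\sum(\cK\eta)u\le\sum\eta u$ for all $\eta\ge0$. Since $Ca^{-3/4}K\le\eps$, we obtain for $\eta=\1_{Y'}$
\begin{equation}
\mathcal H-E(\xi)\ge\sum_x\eta(x)h_x-\sum_x\big(C\eps\,\eta+\eps\,\cK\eta\big)(x)\,\hh_x-C\sum_{d\in\cD}\eta(d).
\label{weights}
\end{equation}
Integrating over level sets extends \eqref{weights} to all $0\le\eta\le1$ with $\eta=1$ on $Y$. We choose
$$\eta=\min\Big(1,\ \sum_{n\ge0}(\sqrt\eps\,\cK)^n\1_Y\Big).$$
Then $\eps\cK\eta\le\sqrt\eps\,\eta$ and $\sum_{x\notin Y}\eta u\le2\sqrt\eps|Y|$. As $u=1$ on $\cD$, \eqref{local} follows. For the last assertion, take $Y=\{x\}$ and the trivial partition.
\end{proof}

\subsection{Expansion along a cluster}

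We consider either one stable Hamiltonian, or two independent stable copies on the tensor product of their Fock spaces. In the second case $H$, $E$ and $h_x$ denote sums over the two copies. Fix a set $\Delta\subset\bA$ that contains all defect sites.

For $x\notin\Delta$ we use a \emph{freezing projector} $P_x$. It is $\1(q_x=0)$, except in Section~\ref{sec:compare}, where it is $\Pi_x\otimes\Pi_x$. In both cases $P_x$ commutes with every $h_y$, $R_{yz}$ and $\trho_y$, and
$$h_x\ge g(1-P_x),\qquad q_xP_x=0,\qquad \trho_xP_x=0.$$

Imaginary time is cut into slabs of length $\tau$, labelled by $j=-T,\dots,T-1$. A \emph{cube} is a pair $(x,j)$. For a set $S$ of cubes, $S_j$ is the set of its sites in slab $j$. Each slab has a Hamiltonian $H_j$, which is $H$ or a modification of it. For $F\subset\Lambda\setminus\Delta$ and $P_F=\prod_{x\in F}P_x$, put
$$\cU_j(F)=P_F\exp\big(-\tau P_F(H_j-E)P_F\big)P_F.$$

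Cubes with $x\notin\Delta$ may be marked as \emph{active} or as \emph{frozen}. Let $\sA$ and $\sF$ be the sets of active and frozen cubes. Given a unit vector $\Phi$ with a definite number of particles in each copy, we define the \emph{amplitude} as the time-ordered product
\begin{equation}
\cA=\Big\langle\Phi,\prod_j\Big(\sum_{A\subset\sA_j}(-1)^{|A|}\,\cU_j(\sF_j\cup A)\Big)\Phi\Big\rangle.
\end{equation}
By construction, leaving a cube unmarked gives the sum of the amplitudes in which it is active and in which it is frozen.

To \emph{insert} a form $O$ in slab $j$ means to add $\lambda O$ to $H_j$ and to differentiate at $\lambda=0$. All inserted forms conserve the number of particles of each copy. If $\Phi$ is a ground state and nothing is marked or modified, a single insertion gives $\cA=-\tau\langle\Phi,O\Phi\rangle$.

For a form $V$ in slab $j$, let $V(z)$ be obtained by multiplying its off-diagonal part $P_xV(1-P_x)+(1-P_x)VP_x$ by $z_x$, for each $x\in\sA_j$. The \emph{size} of an insertion $O$ acting on a set $X$ of sites is the least $\ell$ such that
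$$|\langle\Psi,O(z)\Psi\rangle|\le\ell\,\Big\langle\Psi,\Big(1+\sum_{x\in X}h_x\Big)\Psi\Big\rangle\qquad\text{whenever all }|z_x|\le a^{1/8}.$$

\begin{lemma}\label{lem:amp}
Let $S\supset\sA$ be a set of cubes, $m$ of which have their site in $\Delta$. Suppose that in each slab, and in each copy, $H_j$ differs from $H$ only in two ways. Its long-range term is $S_j$-partitioned, and the $V_{xy}$ meeting $S_j$ are replaced by symmetric forms bounded by $3\Theta_{xy}$. Insert $n$ forms of sizes $\ell_i$, all acting on cubes of $S$. Let $p_i\ge1$ be numbers such that $\sum1/p_i\le3$, the sum being over the insertions that act on any given cube. Then
\begin{equation}
|\cA|\le C^{|S|+n}\,e^{C\tau m}\,\delta^{|\sA|}\prod_{i=1}^n\tau p_i\ell_i.
\label{amp}
\end{equation}
\end{lemma}

\begin{proof}
We use complex parameters as in \cite{Y1}. Add the terms $\lambda_iO_i$, with $|\lambda_i|\le(\tau p_i\ell_i)^{-1}$, and let $H_j(z)$ be the resulting Hamiltonian with $|z_x|\le a^{1/8}$. At fixed particle numbers this is a holomorphic family of closed sectorial forms, so its semigroup is holomorphic in $(z,\lambda)$ \cite{Kato}.

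The diagonal and off-diagonal parts of $V$ at $x$ are $(V\pm JVJ)/2$, where $J=1-2P_x$ is unitary and commutes with $\Theta_{xy}$. Hence the modified $V_{xy}(z)$ are bounded by $3(1+a^{1/8})^2\Theta_{xy}\le12a^{1/4}\Theta_{xy}$. Let $n_j$ be the number of insertions in slab $j$. Lemma~\ref{lem:local}, applied to each copy, gives
\begin{equation}
{\rm Re}\,H_j(z)-E\ge\Big(\frac12-\frac3\tau\Big)\sum_{x\in S_j}h_x-C\sqrt\eps|S_j|-C|S_j\cap\Delta|-\frac{n_j}\tau.
\label{re}
\end{equation}
This inequality is preserved by compression with $P_{\sF_j}$.

Let $\cU(z)$ be the evolution in the slab with $\sF_j$ frozen. When $z_x=0$ it commutes with $P_x$, and $P_x\cU(z)$ is the evolution with $x$ frozen too. Denoting evaluation at $z_x=0,1$ by ${\rm ev}_x^{0},{\rm ev}_x^{1}$, we get
$$\sum_{A\subset\sA_j}(-1)^{|A|}\cU_j(\sF_j\cup A)=\prod_{x\in\sA_j}\Big(({\rm ev}^1_x-{\rm ev}^0_x)+(1-P_x)\,{\rm ev}^0_x\Big)\,\cU.$$
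Expand the product. By Cauchy's formula, each factor ${\rm ev}^1_x-{\rm ev}^0_x$ gains $(a^{1/8}-1)^{-1}$. Each factor $(1-P_x){\rm ev}_x^0$ restricts the evolution to an invariant subspace where $h_x\ge g$, so by \eqref{re} it gains $e^{-\tau g/4}$. Both gains are at most $2\delta$. Since $\tau\sqrt\eps\le1$, the other terms of \eqref{re} cost at most $C^{|S|+n}e^{C\tau m}$ in total. Cauchy's formula in the $\lambda_i$ gives \eqref{amp}.
\end{proof}

Two cubes are \emph{adjacent} if their sites are close and their slabs differ by at most one. A \emph{polymer} $\cP$ is a connected set of cubes with sites outside $\Delta$. Its boundary $\partial\cP$ consists of the other such cubes adjacent to it. At most $C^n$ polymers of size $n$ contain a given cube. A polymer is \emph{inner} if it meets neither the first nor the last slab and has no site close to $\Delta$.

Let $c$ be an unmarked cube which is not adjacent to an active one. Split all unmarked cubes into active and frozen, and sum back those that are neither in the active component of $c$ nor in its boundary. This gives
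\begin{equation}
\cA=\cA[c\text{ frozen}]+\sum_{\cP\ni c}\cA[\cP\text{ active},\ \partial\cP\text{ frozen}].
\label{explore}
\end{equation}
In the same way, starting with no marks and leaving a set $\mathsf X$ of cubes unmarked,
\begin{equation}
\cA=\sum_{\cP\supset\mathsf X}\cA[\cP\setminus\mathsf X\text{ active},\ \partial\cP\text{ frozen}],
\label{root}
\end{equation}
where every component of $\cP$ must meet $\mathsf X$.

We shall use the following \emph{conservation of charge}. Suppose that $\partial\cP$ is frozen, that no site of $\cP$ is close to $\Delta$, and that the insertions commute with $q(\cP_j)=\sum_{x\in\cP_j}q_x$. An electron can only hop between close sites, and it cannot hop to or from a frozen one. Hence $q(\cP_j)$ is conserved within slab $j$, in each copy. A site enters or leaves $\cP$ only when it is frozen, and then $q_x=0$. So $q(\cP_j)$ takes the same value in all slabs.

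In particular, \emph{an inner polymer is neutral in every slab}. If it contains no site of $\bA$, then it contains no electron. If it contains a site $y$ and also a site of $\bA$, then $1\le e^{7|\cP|}u(y)$.

\subsection{External charges do not lower the energy}

\begin{proposition}\label{prop:stable}
For $a$ large enough, $H=H(0)$ is stable.
\end{proposition}

\begin{proof}
The function $E(\xi)$ is bounded below because $D\ge0$. It is weakly-$*$ continuous on bounded sets, since $w_\ell$ is continuous and only finitely many particle numbers matter. Thus $E(\xi)+\eps|\xi|$ has a minimizer $\xi_*$. By the triangle inequality $H(\xi_*)$ is stable, so that Lemmas~\ref{lem:local} and~\ref{lem:amp} apply to it. We show that $\xi_*=0$.

Let $\omega$ be the expectation in a ground state of $H(\xi_*)$, and let $r\in\overline{\cC_x}$. We claim that
\begin{equation}
\big|\omega\big(D(\delta_r,\trho)\big)\big|\le C(K+M)/a\le\eps/2.
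\label{potential}
\end{equation}
The sites of $\cD$ contribute at most $CM/a$, by Lemma~\ref{lem:local}. For the other sites $y$, take $\Delta=\cD$, insert $D(\delta_r,\trho_y)$ in slab $0$, and apply \eqref{explore} at $(y,0)$. The frozen term vanishes. We sum over $y$ and group the terms according to the polymer $\cP$.

If $\cP$ is inner, it is neutral. We may therefore replace each $\trho_y$, $y\in\cP_0$, by $\trho_y-q_y\delta_{r'}$, where $r'/a$ is a fixed site of $\cP$. By \eqref{wl} the new insertion has size at most $C^{|\cP|}a^{-1}k(x,y)$. It gives zero unless $\cP$ has a site in $\bA$. By \eqref{amp} and \eqref{sums}, the inner polymers contribute at most
$$\frac Ca\sum_yk(x,y)u(y)\sum_{\cP\ni(y,0)}(C\delta)^{|\cP|}\le\frac{CK}a.$$
For the other polymers we use that the original insertion has size at most $C/a$. Those with a site close to $\cD$ contribute at most $CM/a$. Those that reach the first or last slab have at least $T$ cubes, and their contribution tends to zero as $T\to\infty$. This proves \eqref{potential}.

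Now use $\omega$ as a trial state for $H((1-t)\xi_*)$. The minimality of $\xi_*$ gives
$$t\eps|\xi_*|\le E((1-t)\xi_*)-E(\xi_*)\le-tD(\xi_*,\xi_*)-t\,\omega\big(D(\xi_*,\trho)\big)+O(t^2).$$
Letting $t\downarrow0$ and using \eqref{potential}, we find $\eps|\xi_*|\le\eps|\xi_*|/2$. Hence $\xi_*=0$.
\end{proof}

We write $E=E(0)$ from now on.

\begin{lemma}\label{lem:ghost}
The ground states of $\widehat H$ contain no ghost. Hence $E+c_\nu$ is the physical energy in the box.
\end{lemma}

\begin{proof}
In a state with ghosts, single out one of them. Then $H$ acts as $\mathfrak t-\mu+\varphi(r)+H$. Here $r$ is the position of this ghost, $\varphi(r)$ is the potential of all other charges, and the last $H$ acts on the other electrons.

Ghosts live where two of the $\cC_x$ overlap, at distance at least $a/8$ from all nuclei. Dropping the repulsion $w_s$ and using \eqref{wl} for the neutral atoms, we get $\varphi(r)\ge D(\delta_r,\trho)-CK/a$. By stability,
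$$H+D(\delta_r,\trho)=H(\delta_r)-\frac{w_\ell(0)}2\ge E-\eps-\frac Ca.$$
So states with ghosts have energy at least $E+|\mu|/2$.
\end{proof}

The following observation lets us pass to the whole space. Let $\Phi$ be a ground state of $F_\nu$, and let $\Phi_L$ be a smooth normalized truncation of $\Phi$ to the box. By exponential decay and Lemma~\ref{lem:ghost}, $\langle\Phi_L,(H-E)\Phi_L\rangle=O(e^{-cL})$. Take $T=L$ and use $(1-e^{-t})^2\le t$. For a bounded local $O$ inserted in slab $0$, with no marks, we obtain
\begin{equation}
\cA=-\tau\langle\Phi,O\Phi\rangle+o(1)\qquad\text{as }L\to\infty.
\label{whole}
\end{equation}
The same holds for two copies.

\subsection{Proof of Theorem~\ref{thm:mott}: the gap of a dilute crystal}\label{sec:mott}

We use one copy, with $\Delta=\emptyset$.

\step1{Charged states have higher energy}
Let $\Phi$ be an eigenvector of $H$ with eigenvalue $E+e$ and total charge $Q=\sum q_x\neq0$. With no marks, $\cA=e^{-2T\tau e}$. Apply \eqref{root} with $\mathsf X=\Lambda\times\{-T\}$. By conservation of charge, $q(\cP_j)=Q$ in every slab. So only the polymers that meet all the slabs contribute, and Lemma~\ref{lem:amp} gives
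\begin{equation}
e^{-2T\tau e}\le C^{|\Lambda|}\sum_{n\ge2T-1}(C\delta)^n.
\label{span}
\end{equation}
Letting $T\to\infty$, we get $e\ge-\log(C\delta)/\tau\ge\beta/2$.

By Lemma~\ref{lem:ghost}, and after taking $L\to\infty$,
$$E_\bB(N)-\mu N\ge E_\bB(N_0)-\mu N_0+\beta/2\qquad\text{for }N\ne N_0.$$
We use this for $\mu=\mu_1$ and $\mu=\mu_2$, with the smaller $\kappa$ and the larger $a_0$. This proves \eqref{kink}. It also shows that the eigenfunctions for $E_\bB(N_0)$ are the ground states of $F_\bB$.

\step2{Decay of the density matrix}
Let $v\in L^2(\cC_x)$ and $v'\in L^2(\cC_y)$ be normalized, with $x\neq y$. Insert in slab $0$ the operator $O=c^*(v)c(v')$, which moves an electron from $y$ to $x$. Apply \eqref{root} with $\mathsf X=\{(x,0),(y,0)\}$.

Suppose that the component of $(x,0)$ is inner and does not contain $(y,0)$. Its charge starts and ends at zero, and it is changed exactly once, by $O$. Such a term vanishes. In all other terms $|\cP|\ge\min(|x-y|/7,T)$. Lemma~\ref{lem:amp} and \eqref{whole} give
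$$|\langle\Phi,O\Phi\rangle|\le C_a(C\delta)^{|x-y|/7}\le C_ae^{-|x-y|}.$$
If $\psi$ is supported in $\Gamma_x$, then $\chi\psi$ has at most $27$ nonzero components. So \eqref{decay} follows.\qed

\subsection{Proof of Theorem~\ref{thm:hubbard}: the Hubbard model}

We may assume $t\neq0$. Divide \eqref{hub} by $U$ and put $a=U/|t|$. The result has the form \eqref{H}, with $h_x=q_x^2/2$, $R_{xy}=0$, $\trho_x=q_x$ and $D=W/U$. The $V_{xy}$ are the hopping terms, $\Omega_x$ is any singly occupied state, and external charges are vectors $\xi\in\R^\Lambda$. The bound \eqref{V} holds with $\bA=\Lambda$ and $\sigma=2$, so $K$ is bounded. Lemmas~\ref{lem:local} and~\ref{lem:amp} use nothing about $D$ except its positivity and \eqref{stable}.

Stability now follows from Gaussian domination, as in \cite{KK}. The transformation $c_{x\downarrow}\mapsto(-1)^{x_1+x_2+x_3}c^*_{x\downarrow}$ preserves the hopping and turns $q_x$ into $n_{x\uparrow}-n_{x\downarrow}$. Taking a square root of $W$, we can write
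$$H(\xi)=A\otimes1+1\otimes A+\sum_i(B_i\otimes1-1\otimes B_i+b_i)^2.$$
The matrices $A$ and $B_i$ are real, symmetric and independent of $\xi$, and the real numbers $b_i$ are linear in $\xi$. For such operators, \cite[Lemma 4.1]{DLS} states that ${\rm Tr}\,e^{-sH(\xi)}\le{\rm Tr}\,e^{-sH(0)}$ for all $s>0$. Hence $E(\xi)\ge E(0)$.

We can therefore repeat Step 1 of Section~\ref{sec:mott}. As $|q_x|\le1$, the polymer has at least $|Q|$ cubes in every slab. The sum in \eqref{span} then starts at $|Q|(2T-1)$, and we get $e\ge\beta|Q|/2$.\qed

\subsection{Comparison of two crystals}\label{sec:compare}

We now assume \textbf{(A2)}. Let $H^1$ and $H^2$ be two Hamiltonians of the form \eqref{H} on the same $\Lambda$. Suppose that all their terms which do not meet $\Delta$ coincide. We put
$$G(x)=\sum_{d\in\Delta}k(x,d).$$
The components of a set of sites are defined by the relation of being close.

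\begin{proposition}\label{prop:compare}
Let $O$ be a form acting on $X\subset\Lambda\setminus\Delta$, bounded by $\ell(1+\sum_Xh_x)$, which conserves the number of particles in each component of $X$. Insert $O\otimes1-1\otimes O$ in slab $0$, with no marks. Then
\begin{equation}
|\cA|\le C_a^{|X|}\,\ell\,\Big(\max_{x\in X}G(x)+|\Lambda|e^{-T}\Big).
\label{compare}
\end{equation}
If $y\notin\bA$ is a component of $X$ by itself and $O$ vanishes when $n_y=0$, then $\max_XG$ may be replaced by $u(y)\max_XG$.
\end{proposition}

\begin{proof}
We grow a cluster from $X$ until it reaches $\Delta$ or the ends of the time interval. A cluster that stops earlier contributes nothing, by the symmetry between the two copies. This is an operator version of disagreement percolation \cite{BM}. The interpolation is that of Battle, Brydges and Federbush \cite{BF,Br}.

\step1{The couplings to be cut}
Let $\cE_x$ be the partial expectation in $\Omega_x$ for $x\notin\Delta$, and let $\cE_x=0$ for $x\in\Delta$. Set $V^\circ_{xy}=(1-\cE_x)(1-\cE_y)V_{xy}$ if $x$ and $y$ are not close, and $V_{xy}^\circ=0$ if they are. For $x\ne y$, let $J_{xy}$ be the sum over the two copies of
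$$V^\circ_{xy}+D(\trho_x,\trho_y).$$
Then $P_yJ_{xy}P_y=0$ for $y\notin\Delta$. For $s\in[0,1]$, the form $V_{xy}-(1-s)V^\circ_{xy}$ is bounded by $3\Theta_{xy}$. As an insertion, $V^\circ_{xy}$ has size at most $k(x,y)$.

\step2{The exploration}
We start with \eqref{root} for $\mathsf X=X\times\{0\}$, and we call $\cP^0$ the resulting set. If one of its components is not inner, we stop.

Suppose that inner polymers $\cP^0,\dots,\cP^n$ have been constructed, and that their union $S$ has a frozen boundary. Introduce a parameter $s_n$ which multiplies, in each slab $j$, all the $J_{xy}$ with $x\in S_j$ and $y\notin S_j$. The earlier parameters $s_0,\dots,s_{n-1}$ are kept. For a cube $c\in\cP^i$, they already multiply these couplings by $s(c)=s_i\cdots s_{n-1}$. Each parameter interpolates linearly between keeping and cutting a set of couplings. So the long-range term remains $S_j$-partitioned.

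We claim that the amplitude vanishes at $s_n=0$. Let $x\in S_j$ and $y\notin S_j$. If these sites are close, then $y$ is frozen, so $R_{xy}$ disappears and $V_{xy}$ becomes $\cE_yV_{xy}$. If they are not close, what remains is $(\cE_x+\cE_y-\cE_x\cE_y)V_{xy}$, a sum of one-site terms. The evolution in each slab is thus the product of an operator on $S_j$ and an operator on its complement.

A site enters or leaves $S$ only in the state $\Omega_x\otimes\Omega_x$. Therefore the amplitude is the product of a number computed on $S$ alone and a number computed outside $S$. No fermionic sign arises, because all the operators are even. The first number involves only terms that do not meet $\Delta$. Exchanging the two copies leaves all of them unchanged, except the insertion of $O\otimes1-1\otimes O$, which changes sign. So this number is zero, as claimed.

The amplitude is thus the integral over $s_n\in[0,1]$ of its derivative. The derivative is a sum over cubes $c=(x,j)\in S$ and $c'=(y,j)\notin S$, with $s(c)J_{xy}$ inserted in slab $j$. We call this insertion a \emph{line} with parent $c$. If $y\in\Delta$, we stop. If $c'$ is frozen, the term vanishes. Otherwise we apply \eqref{explore} at $c'$. The frozen term vanishes again, and we obtain a new polymer $\cP^{n+1}\ni c'$. We continue if it is inner and stop if it is not. The process ends, since there are finitely many cubes.

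\step3{The size of the lines}
Suppose that $\cP^{n+1}$ is inner. We sum over $c'\in\cP^{n+1}$ and use neutrality to replace $\trho_y$ by $\trho_y-q_y\delta_{r'}$, where $r'/a$ is a fixed site of $\cP^{n+1}$. By \eqref{wl} and the bound $(n_x+Z_x)^2/a\le C(1+h_x)$, the line then has size at most $C^{|\cP^{n+1}|}k(x,y)$. It gives zero unless $\cP^{n+1}$ has a site in $\bA$. So we may include a factor $u(y)$ in this bound.

For the last line of a term we use instead the neutrality of the component of $S$ that contains the parent. The factor $s(c)$ is constant on this component. The line then has size at most $C^{|S|}k(x,y)$.

Let $d_c$ be the number of lines with parent $c$. We apply Lemma~\ref{lem:amp} with $p=1$ for $O$, and with $p=d_c+1$ for each line with parent $c$. At most one cube with its site in $\Delta$ is involved. Since $(d+1)^d\le e^dd!$, each final term is bounded by $C_a^{|X|}\ell$ times the integral over the parameters $s_i$ of
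$$\mathsf W=(C\delta)^{\sum_i|\cP^i|}\prod_{\rm lines}s(c)\,(d_c+1)\,\tau\,k(x,y)\,u(y).$$
In this product $s(c)$ and $d_c$ take their values just before the line is added, and $u(y)$ is omitted for the last line.

\step4{Summation}
Put $\widehat G(x,j)=G(x)+|\Lambda|e^{|j|-T}$. This function changes by at most a factor $C$ between adjacent cubes. By \eqref{sums}, $\sum_yk(x,y)u(y)\widehat G(y,j)\le CK\widehat G(x,j)$. For an unfinished exploration let
$$\mathfrak m=\sum_{c\in S}s(c)(d_c+1),\qquad \mathfrak g=\max_S\widehat G.$$
Let $\Sigma_n$ be the sum and integral of $\mathsf We^{\mathfrak m}\mathfrak g$ over the unfinished explorations with $n$ lines.

When a line and an inner polymer $\cP\ni(y,j)$ are added, the new values satisfy
$$\mathfrak m'\le s_n\mathfrak m+1+|\cP|,\qquad \mathfrak g'\le\mathfrak g+C^{|\cP|}\widehat G(y,j).$$
The sums over $\cP$ and $y$ give a factor $C\tau K\delta\,\mathfrak g$. The sum over the parent gives a factor $\mathfrak m$, and $\int_0^1\mathfrak m\,e^{s\mathfrak m}ds\le e^{\mathfrak m}$. Hence
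$$\Sigma_{n+1}\le C\tau K\delta\,\Sigma_n\le\frac12\Sigma_n.$$

For a last line with parent $(x,j)$, we have
$$\sum_{d\in\Delta}k(x,d)+\sum_yk(x,y)\sum_{\substack{\cP\ni(y,j)\\ \text{not inner}}}(C\delta)^{|\cP|}\le C\widehat G(x,j).$$
Indeed, if $\cP$ has a site close to $d\in\Delta$, then $k(x,y)\le C^{|\cP|}k(x,d)$. If $\cP$ reaches the first or last slab, then $|\cP|\ge T-|j|$. So the explorations that stop at line $n+1$ contribute at most $C\tau\Sigma_n$.

The same bounds show that $\Sigma_0$, and the terms that stop with no line, are at most $C\max_X\widehat G(x,0)$. Summing over $n$ gives \eqref{compare}.

In the special case of the statement, consider the component of $(y,0)$ in $\cP^0$. If it is inner and has no site in $\bA$, it contains no electron and the term vanishes. Otherwise it comes close to $\bA$, which provides the factor $u(y)$, or it reaches the first or last slab.
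\end{proof}

\subsection{Proof of Theorem~\ref{thm:defect}: thermodynamic limit with a defect}

\step1{Local observables}
A local observable acts on a cube $X$ of sites. Compare two finite crystals $\bB,\bB'\subset\bA$, taking for $\Delta$ their symmetric difference. When both contain the atoms in $X$, Proposition~\ref{prop:compare} and \eqref{whole} give
$$|\omega_\bB(O)-\omega_{\bB'}(O)|\le C_a^{|X|}\|O\|\max_{x\in X}\sum_{d\in\Delta}k(x,d).$$
The right side tends to zero as $\bB$ and $\bB'$ exhaust the crystal. This proves i). Comparing $\bB$ with and without the defect, with $\Delta=\cD$, proves iii) in the same way. The estimate in iii) is trivial when $X$ meets $\cD$.

\step2{The energy}
Let $R$ be so large that all sites close to $\cD$ lie in $\{|x|\le R\}$. Let $\bB$ contain all atoms of the crystal in this ball, and put $X_R=\{x\in\bA\cap\Lambda:\ |x|>R\}$. Multiply by $t\in[0,1]$ all the $V_{xy}$ that meet $X_R$. Denote by $E^\cD_t$ and $E_t$ the resulting ground state energies with and without the defect. They are concave in $t$. For almost every $t$, and for any ground states $\omega^\cD_t$ and $\omega_t$,
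$$\frac d{dt}\big(E^\cD_t-E_t\big)=\sum_{\{x,y\}\cap X_R\ne\emptyset}\big(\omega^\cD_t(V_{xy}^\cD)-\omega_t(V_{xy})\big),$$
where $V^\cD_{xy}=V_{xy}$ unless the pair meets $\cD$.

Let $x\in X_R$ and take $\Delta=\cD$. We claim that each term is at most
$$C_a\,k(x,y)\,u(y)\,\big(G(x)+G(y)\big).$$
For $y\notin\cD$ this is Proposition~\ref{prop:compare} with $X=\{x,y\}$ and $T\to\infty$. Its last assertion is needed when $y\notin\bA$ is not close to $x$. For $y\in\cD$ the claim follows from Lemma~\ref{lem:local}, since $u(y)=1$ and $G(y)\ge1$. By \eqref{sums} we conclude that
\begin{equation}
\big|(E^\cD_1-E_1)-(E^\cD_0-E_0)\big|\le C_a\sum_{x\in\bA,\ |x|>R}G(x).
\label{switch}
\end{equation}

At $t=0$, each $\Pi_x$ with $x\in X_R$ commutes with the Hamiltonian. Lemma~\ref{lem:local} with $Y=\{x\}$ shows that $\Pi_x=1$ in the ground states. On that subspace, all terms that meet $X_R$ vanish. Therefore $E^\cD_0-E_0$ does not depend on $\bB$. The change of $c_\nu$ caused by the defect does not depend on $\bB$ either.

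Apply \eqref{switch} to two crystals $\bB$ and $\bB'$ in the same box, use Lemma~\ref{lem:ghost}, and let $L\to\infty$. We obtain
$$\big|(F^\cD_\bB-F_\bB)-(F^\cD_{\bB'}-F_{\bB'})\big|\le C_a\sum_{x\in\bA,\ |x|>R}G(x).$$
This proves the existence of the limit and \eqref{rate}.\qed

\appendix
\section{Proof of Proposition~\ref{prop:atoms}}

Let $\phi$ be the $1s$ orbital for the charge $Z$, and let $\pi$ be the projector on $\phi$, acting trivially on the spin. The mean of $|r_1-r_2|$ in $\phi\otimes\phi$ is $35/(16Z)$. The Cauchy-Schwarz inequality then gives Bazley's bound \cite{Baz}
$$\frac1{|r_1-r_2|}\ge\frac{16Z}{35}\,\pi\otimes\pi.$$
The one-body operator is at least $-Z^2/8$ on the range of $1-\pi$. Let $n\le\min(N,2)$ be the occupation of the $1s$ level. We obtain
\begin{equation}
E_{\rm at}(N)\ge\min_n\Big\{-\frac{Z^2}2\,n-\frac{Z^2}8(N-n)+\frac{16Z}{35}\,\1(n=2)\Big\}.
\label{bazley}
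\end{equation}

For hydrogen, $E_{\rm at}(1)=-1/2$, so $\mu_-=-1/2$. Inequality \eqref{bazley} gives $E_{\rm at}(N)\ge-1/2-(N-1)/8$, so $\mu_+\ge-1/8$. Without spin the ground state is simple.

For helium, $E_{\rm at}(1)=-2$, and the usual scaled $1s$ trial state gives $E_{\rm at}(2)\le-(27/16)^2$. Hence $\mu_-<-0.84$. Inequality \eqref{bazley} gives $E_{\rm at}(2+j)\ge-108/35-j/2$, hence $\mu_+>-0.74$. Without statistics, the lowest eigenvalue of the two-electron operator is simple, with a positive symmetric eigenfunction \cite{RS}. The fermionic ground state is the product of this function with the spin singlet, so it is simple.\qed

\end{document}
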